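\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\dv}{\operatorname{div}}
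\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Mirror Symmetry for Log Symplectic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a smooth affine log Calabi--Yau variety with maximal boundary, of any dimension, that carries a logarithmic symplectic form. We prove that every fiber $X$ of its Gross--Siebert mirror family over the structure torus is a symplectic log Calabi--Yau variety with maximal boundary. We then identify the tropicalizations of $U$ and $X$ by an explicit formula in terms of broken lines, and show that their lattices are dual to each other. If the symplectic form is principal, the theta functions on $X$ are therefore indexed by the integer tropical points of $X$ itself. This proves an algebro-geometric form of a prediction of Kontsevich and Soibelman. No cluster structure or torus chart is assumed.
\end{abstract}

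\maketitle
\tableofcontents

\section{Introduction}
\noindent The ground field is $\C$ throughout.

\subsection{Main results}
Lai and Zhou \cite{LZ} proved that a smooth affine log Calabi--Yau surface with maximal boundary occurs in its own mirror family. Much of their work goes into describing the mirror at infinity. It is again log Calabi--Yau, and its boundary divisors correspond to rays in the tropicalization of the original surface. This is why the theta functions on such a surface are indexed by its own tropical points.

In the SYZ picture, surfaces are special because their volume form is symplectic, and so identifies a torus fibration with its dual. The natural setting in higher dimension is therefore the following one.

\begin{defn}
Let $V$ be a variety with canonical singularities, and let $(Z,E)$ be a simple normal crossing (snc) compactification of a resolution of $V$. We call $V$ \emph{log Calabi--Yau} if its smooth locus has a nowhere vanishing top form $\Omega$ such that $\Omega^{\otimes k}$ spans $H^0(Z,k(K_Z+E))$ for all $k\ge1$. The valuations that are monomial along the polar divisor of $\Omega$ form a cone complex $V^\trop(\R)$, and the integer valued ones form $V^\trop(\Z)$. The boundary is \emph{maximal} if $\dim V^\trop(\R)=\dim V$.

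We call $V$ \emph{log symplectic} if it is log Calabi--Yau with maximal boundary and its smooth locus has a symplectic form that extends to a section of $\Omega^2_Z(\log E)$.
\end{defn}

Examples include the surfaces of \cite{LZ}, smooth affine cluster varieties with a nondegenerate log canonical $2$-form, and free symplectic quotients of these by finite groups. Such a variety need not contain an open torus. For instance, the quotient of $\Gm^4$ by $(x_1,x_2,x_3,x_4)\mapsto(x_1^{-1},x_2^{-1},-x_3,x_4)$ has nonabelian fundamental group. The motivating examples are character varieties; see \cite{AB26,Su} for their log Calabi--Yau compactifications.

Fix a smooth affine log symplectic variety $(U,\omega)$ of dimension $n\geq 2$, and an admissible compactification $(Y,D)$ in the sense of Definition \ref{def:adm}. One always exists. Put $B=U^\trop(\R)$. The double residues of $\omega$ define a nondegenerate skew form $\pair{\,}{\,}$, the \emph{residue form}, on the lattice $\Lambda_\sigma$ of each maximal cone $\sigma$ of $B$. By Lemma \ref{lem:residue} we may choose $\omega$ so that this form is integer valued, and we do so. The dual set of integer points is
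\[
B(\Z)^\vee=\{q\in B:\ \pair{q}{\Lambda_\sigma}\subset\Z\text{ for a maximal cone }\sigma\ni q\}.
\]
We call $\omega$ \emph{principal} if the residue form is unimodular, so that $B(\Z)^\vee=B(\Z)$. A surface has exactly two principal forms, one for each orientation of $B$.

Let $X=\Spec A$ be the fiber of the mirror family of \cite{GS} over an arbitrary point $t\in\operatorname{Hom}(H_2(Y,\Z),\C^*)$. Thus $A=\bigoplus_{p\in B(\Z)}\C\cdot\theta_p$.

\begin{thm}\label{thm:sympl}
The mirror $X$ is an affine log symplectic variety of dimension $n$. In particular, it has symplectic singularities.
\end{thm}

The main theorem determines all the tropical points of $X$. Call a point $x$ of a maximal cone $\sigma$ \emph{generic} if its coordinates are linearly independent over $\Q$. Summing over broken lines ending at $x$ expands each $f\in A$ as a formal series $\varepsilon_x(f)=\sum_{m\in\Lambda_\sigma}c_mz^m$.

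\begin{thm}\label{thm:main}
For generic $x$ and $f\neq0$, the minimum
\begin{equation}\label{eq:formula}
v_x(f)=\min\{\pair{x}{m}:\ z^m\text{ occurs in }\varepsilon_x(f)\}
\end{equation}
exists. The assignment $x\mapsto v_x$ extends to a piecewise linear homeomorphism
\[
\nu:U^\trop(\R)\xrightarrow{\ \sim\ }X^\trop(\R),\qquad q\mapsto v_q,
\]
with the following properties.
\begin{enumerate}
\item It identifies the residue forms of $U$ and $X$, and it maps $B(\Z)^\vee$ onto $X^\trop(\Z)$.
\item For $0\ne f\in A$, the function $q\mapsto v_q(f)$ is locally concave for the integral affine structure defined by $(Y,D)$.
\item Let $v_q^-$ be the valuation obtained from $-\omega$ in place of $\omega$. For every $q\in B(\Z)^\vee$ there are a field $K\supset\C$ and a dominant morphism $\mathbb{G}_{m,K}\to X$ along which the orders of vanishing at $0$ and $\infty$ are $v_q$ and $v_q^-$.
\end{enumerate}
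\end{thm}

\begin{cor}\label{cor:basis}
If $\omega$ is principal, then $\nu$ identifies $U^\trop(\Z)$ with $X^\trop(\Z)$, and
\[
H^0(X,\cO_X)=\bigoplus_{q\in X^\trop(\Z)}\C\cdot\theta_q .
\]
\end{cor}

Part (3) gives a geometric meaning to the choice of orientation in \cite{LZ}: the two indexings record the two ends of a covering family of twice punctured rational curves.

These results extend the description of the mirror at infinity to all dimensions, but they do not extend all of \cite{LZ}. We do not prove that $U$ itself is a fiber of its mirror family when $\omega$ is principal. For surfaces that step uses toric models and a Torelli theorem.

\subsection{Connections to other works}
\subsubsection{Complex integrable systems}
Kontsevich and Soibelman \cite[\S1.2, \S1.3, \S6]{KS} predicted that the mirror of a complex integrable system of Hitchin type is an affine symplectic log Calabi--Yau variety whose skeleton is the base of the system. Theorems \ref{thm:sympl} and \ref{thm:main} prove this for intrinsic mirrors, with $U$ in the role of the Betti moduli space and $B$ in the role of the base. The idea that a structure with Hamiltonian walls encodes a neighborhood of the boundary of a Poisson variety is theirs. Our Proposition \ref{prop:factor} is a version of the factorization in \cite[\S2.1]{KS}.

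\subsubsection{Surfaces and cluster varieties}
For the mirrors of surfaces constructed in \cite{GHK}, the boundary valuations are described in \cite{LZ} and \cite{Man} using straight lines in $B$. For cluster varieties, the exchange of a lattice with its dual is the Langlands duality of Fock and Goncharov \cite{FG}, realized through theta functions in \cite{GHKK} and compared with the Gross--Siebert construction in \cite{AB23}. In that setting an open torus identifies the tropicalization with a vector space. The conservation of angular momentum along broken lines was used in rank two in \cite{CGM}.

\subsubsection{General mirrors}
Keel, White and Yu \cite{KWY}, extending \cite{KY}, show that the fibers of their mirror family over the structure torus are log canonical, and they conjecture that the singularities are canonical. See also \cite{Bud} for a mirror defined through loop spaces. Proposition \ref{prop:lc} follows the usual route to such statements, by degenerating to a Stanley--Reisner scheme. The idea of excluding log canonical centers by finding functions with poles is due to Keel; see \cite{CMMM}.

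\subsection{Outline of the paper}
Section \ref{sec:symp} introduces the residue form. Section \ref{sec:mirror} recalls the mirror construction and shows that all walls are Hamiltonian. Section \ref{sec:poisson} constructs the symplectic form on $X$ and a log canonical compactification. In Section \ref{sec:val} we bound the angular momentum of broken lines and use the bound to construct $\nu$. We find that $\nu$ is a branched cover of the skeleton of $X$, which gives Theorem \ref{thm:sympl}. In Section \ref{sec:degree} we show that its degree is one, by a homotopy built from local Hamiltonian torus actions.

\section{Log Symplectic Varieties and Their Tropicalizations}\label{sec:symp}

\subsection{Minimal models and admissible compactifications}
Given a rational top form $\Omega$, a \emph{minimal model} is a projective $\Q$-factorial dlt pair $(Z,E)$ with $E=-\dv\Omega$. We use the following known facts; see \cite[\S4.4]{Kol}, \cite{KX}, \cite[Theorem 4.5]{NXY} and \cite[\S1.2]{GS}.

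\begin{lem}\label{lem:dlt}
Let $(Z,E)$ be a minimal model with a $0$-stratum. Every stratum contains a $0$-stratum. Every $1$-stratum is a $\mathbb P^1$ containing exactly two, and the pair is snc along it. The boundary of every stratum of dimension at least $2$, including $Z$, is connected.
\end{lem}

The cone complex of $(Z,E)$ is therefore a \emph{normal pseudomanifold}. That is, it has pure dimension, each codimension one cone lies in two maximal cones, and the maximal cones containing a given cone are connected through codimension one cones containing it. These properties persist under subdivision. By the residue theorem on the $1$-strata, the iterated residues of $\Omega$ at the $0$-strata agree up to sign, and their signs orient the pseudomanifold.

Let $(Y,D)$ be a projective snc compactification of $U$, with $D=\sum_{i\in I}D_i$. A component is \emph{good} if the volume form of $U$ has a pole along it, and a stratum is good if it lies only on good components.

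\begin{defn}\label{def:adm}
The compactification is \emph{admissible} if:
\begin{enumerate}
\item all intersections of components of $D$ are connected;
\item good $1$-strata meet only good components, and the good part of the boundary of each good stratum of dimension at least $2$ is connected;
\item there is an ample divisor $W=\sum a_iD_i$ with all $a_i\in\Z_{>0}$.
\end{enumerate}
\end{defn}

Since the boundary is maximal, (1) and (2) amount to the assumptions of \cite[\S1.1]{GS}. Condition (3) makes the mirror family algebraic.

\begin{lem}\label{lem:exist}
The variety $U$ is the interior of a minimal model, and it has an admissible compactification.
\end{lem}

\begin{proof}
As $U$ is affine, it has an snc compactification $(Y_0,D^0)$ with an ample divisor $W_0$ as in (3). For small $\delta>0$, the divisor $D^0=(D^0-\delta W_0)+\delta W_0$ is $\Q$-linearly equivalent to a big klt boundary. By \cite{BCHM}, the $(K+D^0)$-MMP with scaling of $W_0$ ends with a $\Q$-factorial dlt pair $(Y_1,D^1)$ on which $K+D^1$ is semiample. Now $K+D^0$ has Iitaka dimension zero and is represented by an effective divisor supported on $D^0$. So the MMP does not change $U$, and $(Y_1,D^1)$ is a minimal model. The scaling ensures that the transform $W_1$ of $W_0$ is nef.

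There are finitely many possibilities for $Y_1$ by \cite{BCHM}. We can therefore choose $W_0$ so that $W_1$ remains nef under small changes of its coefficients. The base point free theorem gives a contraction $Y_1\to Y_2$ defined by $W_1$. A contracted curve has degree zero on every component of $D^1$, so it lies in each component that it meets. It follows that it meets neither $U$ nor a $1$-stratum. Hence $Y_2$ is snc along the $1$-strata and at the generic points of all log canonical centers.

Resolve $Y_2$ by blowups away from its snc locus. This creates no good components, so (2) follows from Lemma \ref{lem:dlt}. The blowups have centers in the boundary, so (3) is preserved. Further blowups of strata give (1).
\end{proof}

\subsection{The residue form}
Let $(e_i)$ be the standard basis of $\R^I$. We realize the cone complex of $(Y,D)$ in $\R^I$. Its good cones form a fan $\Sigma$ with support $B$, and $Y_\tau$ denotes the stratum of a cone $\tau$. By \cite[\S1.1]{GS}, $\Sigma$ is a normal pseudomanifold. Away from the cones of codimension two, $B$ has an integral affine structure. Its chart across a codimension one cone $\rho$ is determined by the relation $\sum_i(D_i\cdot Y_\rho)e_i=0$.

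If $x_i$ is a local equation of $D_i$, then $\omega(x_i\partial_{x_i},x_j\partial_{x_j})$ restricts to a regular function on $D_i\cap D_j$, hence to a constant $\pair{e_i}{e_j}$. We put $\pair{e_i}{e_j}=0$ if $D_i\cap D_j=\emptyset$. This defines a skew form on $\R^I$. It is nondegenerate on each maximal cone of $\Sigma$, because $\omega^{n/2}$ is a nonzero multiple of the volume form.

\begin{lem}\label{lem:residue}
\begin{enumerate}
\item For every curve $C\subset D_i$ we have $\sum_j\pair{e_i}{e_j}\,D_j\cdot C=0$.
\item The residue form is parallel for the affine structure on $B$.
\item The form $\omega$ can be chosen so that all $\pair{e_i}{e_j}$ are integers.
\end{enumerate}
\end{lem}

\begin{proof}
The residue of $\omega$ along $D_i$ is a logarithmic $1$-form on $D_i$. Its residue divisor $\sum_j\pair{e_i}{e_j}D_j|_{D_i}$ is therefore zero in cohomology, which proves (1). Taking $C=Y_\rho$ shows that the forms on the two sides of $\rho$ agree when one argument is tangent to $\rho$. By skew symmetry they agree, which proves (2).

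The image of the double residue map on $H^0(Y,\Omega^2_Y(\log D))$ is $\operatorname{Gr}^W_4H^2(U,\C)$, so it is defined over $\Q$. Hence some logarithmic $2$-form has integer residues and is nondegenerate at a good $0$-stratum. It is closed, and its top power is a nonzero multiple of the volume form, so it is symplectic on $U$.
\end{proof}

We orient $B$ by the residue form. Its Pfaffian in an oriented basis of $\Lambda_\sigma$ is a positive integer $N$, independent of $\sigma$.

\begin{lem}\label{lem:sign}
For every $q\in B\setminus\{0\}$ there are a maximal cone $\sigma\ni q$ and a generator $e_j\in\sigma$ with $\pair{q}{e_j}<0$.
\end{lem}

\begin{proof}
The points where this fails are defined, within each open cone, by rational linear inequalities. So suppose it fails at a primitive integer point $q$, corresponding to a divisor $F$ on a toric blowup of $Y$. The $1$-form $\alpha=\operatorname{Res}_F\omega$ then has nonnegative residues along the good boundary components of $F$. Hence it has nonnegative residue along every divisor over $F$ that is monomial along them.

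Choose a minimal model $(Y',D')$ on which $F$ is a divisor. Since $K+D'$ is Cartier, the classification of dlt surface germs shows that the pair is snc at the codimension one points of $F$. On this model, $\alpha$ has poles only along the divisors cut on $F$ by the other components of $D'$. These are poles of the residue of the volume form, so they are monomial in the above sense. The residue theorem on a general complete intersection curve in $F$ now shows that all these nonnegative residues vanish. Thus $\omega$ is degenerate, as a logarithmic form, at a $0$-stratum contained in $F$. This is impossible.
\end{proof}

\section{Review of the Mirror Construction}\label{sec:mirror}

\subsection{The canonical wall structure}
We recall what we need from \cite[\S3]{GS}. Write $\mathbf t^\beta$ for the monomial of a curve class $\beta$. A wall is an $(n-1)$-dimensional rational cone contained in a cone of $\Sigma$. It is swept out by the leg of a family of tropical maps $h$ from a tree with one leg to the cone complex of $(Y,D)$. It carries a function $\exp(\kappa\,\mathbf t^\beta z^{-u})$, where $u\ne0$ is the direction of the leg and $\kappa\in\Q$ is a multiple of a punctured Gromov--Witten invariant.

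We discard walls with $\kappa=0$. For the others, there is a punctured map of class $\beta$ marked by the tree. Each vertex $w$ corresponds to a subcurve, which maps into every $D_i$ such that $h(w)_i>0$. Its class $\beta_w$ satisfies the balancing condition of \cite{ACGS},
\begin{equation}\label{eq:balance}
\sum_{j\in I}(D_j\cdot\beta_w)\,e_j=\sum_{\ell\ni w}u_\ell,
\end{equation}
where $u_\ell$ runs over the outgoing contact orders of the edges and the leg at $w$. In particular $D_j\cdot\beta=u_j$ for all $j$.

\begin{prop}\label{prop:ham}
Every point $q$ of a wall with direction $u$ satisfies $\pair{q}{u}=0$.
\end{prop}

\begin{proof}
Lemma \ref{lem:residue}(1) and \eqref{eq:balance} give $\sum_{\ell\ni w}\pair{h(w)}{u_\ell}=0$ at every vertex. Sum over $w$. If an edge $\ell$ joins $w$ to $w'$, then $h(w')-h(w)$ is proportional to $u_\ell$, so its two contributions cancel. What remains is $\pair{h(w_0)}{u}=0$, where $w_0$ is the vertex of the leg. The leg lies in $h(w_0)+\R u$.
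\end{proof}

\subsection{Broken lines and theta functions}
A broken line with asymptotic direction $p\in B(\Z)\setminus\{0\}$ is a piecewise linear path $\gamma$ coming from infinity. Each segment lies in a maximal cone, carries a monomial $c\,\mathbf t^\beta z^m$, and has velocity $-m$. The first monomial is $z^p$. At a wall, the monomial is multiplied by a term of a power of the wall function. At a codimension one cone $\rho$, the exponent is also parallel transported, and $\beta$ increases by a positive multiple of $[Y_\rho]$. On every segment $\beta$ is effective and
\begin{equation}\label{eq:homog}
m_i+D_i\cdot\beta=p_i\qquad(i\in I).
\end{equation}
Let $\phi$ be the linear function on $\R^I$ with $\phi(e_i)=a_i$. Then \eqref{eq:homog} gives
\begin{equation}\label{eq:degree}
\phi(m)+W\cdot\beta=\phi(p).
\end{equation}

We specialize $\mathbf t^\beta$ to $t(\beta)s^{W\cdot\beta}$ and put $R_k=\C[s]/(s^k)$. Only finitely many walls are nontrivial over $R_k$. Choose successive rational refinements $\Sigma_k$ of $\Sigma$ in which these walls are unions of cones. The maximal cones of $\Sigma_k$ are \emph{chambers}. Its codimension one cones lying in some codimension one cone $\rho\in\Sigma$ are \emph{slabs}.

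To a chamber $\fu\subset\sigma$ one attaches the ring $R_k[\Lambda_\sigma]$. The rings of adjacent chambers in $\sigma$ are identified by $z^m\mapsto z^mf^{\lambda(m)}$, where $f$ is the product of the wall functions between them and $\lambda$ is a primitive normal covector. To a slab in $\rho$ with function $f$ one attaches
\begin{equation}\label{eq:slab}
R_k[\Lambda_\rho][Z_+,Z_-]/(Z_+Z_--f\,\mathbf t^{[Y_\rho]}),\qquad Z_\pm=z^{\pm\zeta},
\end{equation}
where $\zeta$ generates $\Lambda_\sigma/\Lambda_\rho$. Its localizations at $Z_\pm$ are the rings of the two adjacent chambers. Note that $f\equiv1$ modulo $s$.

Let $\V$ be the spectrum of the Stanley--Reisner ring of $\Sigma$. It is a union of copies of $\mathbb A^n$, and it is $S_2$ because $\Sigma$ is a normal pseudomanifold. Let $\V^\circ$ be the complement of its strata of codimension at least two.

\begin{thm}[{\cite[Theorems B and C]{GS}, \cite[\S2, \S3]{GHS}}]\label{thm:GS}
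These charts glue to a flat deformation $\fX_k^\circ$ of $\V^\circ$ over $R_k$. In particular, the identification between two chambers of $\sigma$ does not depend on a path in $\sigma$. The sums of the final monomials of the broken lines with asymptotic direction $p$ define global functions $\vartheta_p$. Together with $\vartheta_0=1$, these form an $R_k$-basis of $H^0(\fX_k^\circ,\cO)$, and this ring is the intrinsic mirror algebra.
\end{thm}

By \eqref{eq:degree}, the construction is graded with $\deg s=1$ and $\deg\vartheta_p=\phi(p)$. So $\cA=\bigoplus_p\C[s]\vartheta_p$ is a graded algebra with $\cA/s^k=H^0(\fX_k^\circ,\cO)$. It is generated by $s$ and the $\vartheta_{e_i}$ with $e_i\in B$, since the latter generate $\cA/s=\cO(\V)$. The mirror fiber at $t$ has coordinate ring $A=\cA/(s-1)$. We regard $\cA$ as a subring of $A[s]$, with $\vartheta_p=s^{\phi(p)}\theta_p$.

A generic point $x\in\sigma$ is interior to a chamber for every $k$. Passing to the limit and setting $s=1$ gives the homomorphism $\varepsilon_x:A\to L_\sigma$ of the introduction. Here $L_\sigma$ is the ring of series $\sum_{m\in\Lambda_\sigma}c_mz^m$ with $\phi(m)\to-\infty$ on the support.

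\section{The Poisson Structure and a Compactification}\label{sec:poisson}

Give each chamber ring the bracket $\{z^m,z^{m'}\}=\pair{m}{m'}z^{m+m'}$. By Proposition \ref{prop:ham}, the normal covector of a wall is a multiple of $\pair{u}{\cdot\,}$. So crossing the wall is a Hamiltonian automorphism
\begin{equation}\label{eq:cross}
\exp\{c\,s^{\phi(u)}z^{-u},\,\cdot\,\},\qquad c\in\C,\quad\phi(u)>0.
\end{equation}
The ring \eqref{eq:slab} becomes toric when we replace $Z_-$ by $Z_-/f$, so it has a bracket given by the same formula. By \eqref{eq:cross}, this bracket restricts to those of both adjacent chambers. Hence $\fX_k^\circ$ is a Poisson scheme. The bracket has degree zero, so $\cA$ and $A$ are Poisson algebras.

Put $[f_1,\dots,f_n]=N^{-1}\Pf(\{f_i,f_j\})$. In a chamber this is the logarithmic Jacobian $\det(z_i\,\partial f_j/\partial z_i)$, where $z_1,\dots,z_n$ are the monomials of an oriented basis. Define
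\[
\Omega=\frac{df_1\wedge\dots\wedge df_n}{[f_1,\dots,f_n]},
\]
which is independent of the choice of $f_j\in A$ with nonzero denominator.

\begin{prop}\label{prop:lc}
\begin{enumerate}
\item $\cX=\Spec\cA$ is a normal variety, $\dv(\Omega\wedge d\log s)=-\V$, and $(\cX,\V)$ is log canonical.
\item Let $\bar X=\Proj\cA$, with reduced boundary $\partial=\bar X\setminus X$. Then $\dv\Omega=-\partial$ and $(\bar X,\partial)$ is log canonical.
\item The bracket defines a symplectic form $\omega_X$ on the smooth locus of $X$, with logarithmic poles at the generic points of $\partial$.
\end{enumerate}
\end{prop}

We fix the sign of $\omega_X$ by $\omega_X(\{f,\cdot\,\},\{g,\cdot\,\})=\{f,g\}$.

\begin{proof}
(1) The $\Gm$-action contracts $\cX$ to a point of $\V$. As $\V$ is an $S_2$ Cartier divisor, $\cX$ is connected and $S_2$. Along $\V^\circ$, it is formally isomorphic to the product of a torus with $\{Z_+Z_-=s^{W\cdot Y_\rho}\}$. There it is normal, and $\Omega\wedge ds$ generates the dualizing sheaf.

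Any $\Gm$-stable prime divisor of $\cX$ meets $\V$ in dimension at least $n-1$, so it meets $\V^\circ$. Thus $\cX$ is regular in codimension one, hence normal, and $\dv(\Omega\wedge ds)=0$. The same local description shows that the different on each component $\mathbb A^n$ of the normalization of $\V$ is the toric boundary. This pair is log canonical, so inversion of adjunction \cite{Kaw} shows that $(\cX,\V)$ is log canonical near $\V$. By the $\Gm$-action it is so everywhere.

(2) We have $\cX\setminus\V=X\times\Gm$. A divisorial valuation $\xi$ of $\C(X)$ has the Gauss extension $\sum f_ds^d\mapsto\min_d(\xi(f_d)+cd)$, which is centered on $\cX$ for $c\gg0$. Its log discrepancy for $(\cX,\V)$ equals that of $\xi$ for $(\bar X,-\dv\Omega)$. So the latter is nonnegative. It is zero for the components of $\partial$, which extend in this way to the components of $\V$.

(3) The Pfaffian of the bracket is dual to a constant multiple of $\Omega$, so the bracket is nondegenerate on the smooth locus. It is $\C[s]$-linear on $\cA$, so the valuation $\xi$ of a component of $\partial$ satisfies $\xi(\{f,g\})\ge\xi(f)+\xi(g)$. This says that the Poisson bivector is logarithmic along that component. By (2) it is nondegenerate there as a logarithmic bivector, so its inverse is a logarithmic form.
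\end{proof}

Let $(Z,E)$ be a $\Q$-factorial dlt modification of $(\bar X,\partial)$. It is a minimal model, and we let $S$ be its cone complex. We do not yet know that $E$ lies over $\partial$.

Let $Z'\to Z$ be a log resolution that is an isomorphism over the snc locus. Let $E'$ be the union of the exceptional locus and the preimage of $E$, with cone complex $S'\supset S$. Let $\Val$ be the space of real valuations of $\C(X)$ that are trivial on $\C$, with the topology of pointwise convergence. The complex $S'$ embeds in $\Val$, and evaluation on the components of $E'$ defines a continuous retraction $\operatorname{ret}:\Val\to S'$ \cite[\S4]{JM}. In particular $S$ is closed in $\Val$. We say that a valuation \emph{has a pole} if it is negative on some element of $A$. Its retraction is then nonzero.

For an injective homomorphism $\lambda:\Lambda_\sigma\to\R$, let $\mathbb K_\lambda$ be the valued field of series $\sum c_mz^m$ with $\lambda(m)\to+\infty$ on the support.

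\begin{lem}\label{lem:jac}
Let $\psi:A\to\mathbb K_\lambda$ be an injective Poisson homomorphism, and let $v$ be the induced valuation of $\C(X)$. Then $v$ lies in the interior of an $n$-dimensional cone of $S$. If $y_1,\dots,y_n$ are boundary coordinates at the corresponding $0$-stratum, $r$ is the residue of $\Omega$ in these coordinates, and $m_j$ is the leading exponent of $\psi(y_j)$, then
\[
r\det(m_1,\dots,m_n)=1 .
\]
\end{lem}

\begin{proof}
The residue field of $v$ is $\C$, so its center on $Z'$ is a closed point. In suitable coordinates there,
$\Omega=g\,y_1^{b_1}\cdots y_n^{b_n}\,d\log y_1\wedge\dots\wedge d\log y_n$
with $g$ a unit and all $b_j\ge0$. By the definition of $\Omega$,
\[
1=g\,y_1^{b_1}\cdots y_n^{b_n}\cdot\frac{[y_1,\dots,y_n]}{y_1\cdots y_n}.
\]
Under $\psi$ the last factor becomes a series of nonnegative valuation with constant term $\det(m_1,\dots,m_n)$. As $v(y_j)>0$, all $b_j$ vanish and $g(0)\det(m_1,\dots,m_n)=1$. Thus the center is a $0$-stratum of the polar divisor. The values $v(y_j)$ are linearly independent over $\Q$, so $v$ is monomial.
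\end{proof}

\section{Boundary Valuations via Broken Lines}\label{sec:val}

\subsection{Angular momentum}
We call $\pair{q}{m}$ the \emph{$q$-weight} of $z^m$, and we give $s$ weight zero. The series $\varepsilon_x(f)$ is usually infinite, but its $x$-weights are bounded.

\begin{prop}\label{prop:bound}
There is a constant $C$ such that every broken line with asymptotic direction $p$, endpoint $x$ and final exponent $m$ satisfies
\[
|\pair{x}{m}|\le C\,\phi(p)\,\phi(x).
\]
\end{prop}

\begin{proof}
At a point $y$ of a segment with exponent $m'$, consider the angular momentum $\pair{y}{m'}$. It is constant on the segment. It is unchanged at walls by Proposition \ref{prop:ham}, and at codimension one cones by Lemma \ref{lem:residue}(2). So we may compute it at any point.

By \eqref{eq:degree}, $\phi(m')$ starts at $\phi(p)>0$ and does not increase. Take the last segment with $\phi(m')\ge0$, and let $y$ be its endpoint and $\beta$ its class. The function $\phi$ increases along all later segments, so $\phi(y)\le\phi(x)$. Also $W\cdot\beta\le\phi(p)$. Since $W$ is ample and $\beta$ is effective, each $|D_i\cdot\beta|$ is bounded by a constant times $\phi(p)$. By \eqref{eq:homog}, so are the coordinates of $m'$. The coordinates of $y$ lie between $0$ and $\phi(x)$, and the bound follows.
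\end{proof}

By continuity, for every $q$ in a closed chamber, the $q$-weights of $\vartheta_p$ in that chamber are bounded by $C\phi(p)\phi(q)$. This holds uniformly in $k$.

\begin{cor}\label{cor:res}
The complex $S$ has dimension $n$, and $\Omega$ has residue $\pm1$ at every $0$-stratum of $(Z,E)$.
\end{cor}

\begin{proof}
Let $x\in\sigma$ be generic, and put $\lambda=-\phi+\delta\pair{x}{\cdot\,}$ for a small, very general $\delta>0$. The map $\varepsilon_x$ is injective, since it comes from localizing and completing the domain $\cA$. By Proposition \ref{prop:bound} it takes values in $\mathbb K_\lambda$, and $\theta_{e_i}$ has leading exponent $e_i$ for $e_i\in\sigma$. The exponents $m_j$ in Lemma \ref{lem:jac} generate the group of leading exponents, so they are a basis of $\Lambda_\sigma$. Hence one residue is $\pm1$, and the others agree with it up to sign.
\end{proof}

We orient $S$ by ordering the coordinates at each $0$-stratum so that the residue is $+1$.

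\subsection{Local Hamiltonian torus actions}
For $\tau\in\Sigma$, let $\cA_\tau$ be the localization of $\cA$ at the $\vartheta_{e_i}$ with $e_i\in\tau$, and let $\hA_\tau$ be its $s$-adic completion. The latter is normal by excellence and has connected spectrum, so it is a domain. For $\tau\subset\sigma$, the map $\hA_\tau\to\hA_\sigma$ is therefore injective.

\begin{lem}\label{lem:grading}
Let $c\in\Sigma_k$ be contained in $\tau$. The ring $\cA_\tau/s^k$ is graded by linear functions on the span of $c$, in such a way that $z^m$ has degree $\pair{\,\cdot}{m}$ in every chamber that contains $c$ and lies in a maximal cone containing $\tau$.
\end{lem}

\begin{proof}
This is the ring of functions on the open subscheme of $\fX^\circ_k$ formed by the charts of the cones $\sigma\supset\tau$ and $\rho\supset\tau$. Each of these cones has a chamber or a slab containing $c$. Two chambers of $\sigma$ containing $c$ can be joined by crossing only codimension one cones containing $c$. The functions on all codimension one cones containing $c$ have degree zero, by Proposition \ref{prop:ham}. In \eqref{eq:slab}, the degrees of $Z_+$ and $Z_-$ are opposite. So $\cA_\tau/s^k$ is the limit of a finite diagram of graded rings and graded maps.
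\end{proof}

For $q\in\tau$ we obtain a grading of $\cA_\tau/s^k$ by $q$-weight. It is compatible with changing $k$ and with enlarging $\tau$. Thus every $F\in\hA_\tau$ is an $s$-adically convergent sum
\begin{equation}\label{eq:comp}
F=\sum_{a\in\R}F_a
\end{equation}
of components of $q$-weight $a$. For $F\in\cA$, the weights that occur are bounded.

\subsection{Charts at infinity}
The charts $\varepsilon_x$ vary with $x$, and the walls may be dense. We now replace them by a single chart for each maximal cone $\sigma$.

Let $G$ be the pronilpotent group whose Lie algebra is topologically spanned by the Hamiltonians $s^{-\phi(m)}z^m$ with $m\in\Lambda_\sigma$ and $\phi(m)<0$. Modulo $s^k$ it acts faithfully on $R_k[\Lambda_\sigma]$. For $c\subset\sigma$, let $G_c$ be the subgroup defined by the condition that $\pair{q}{m}\ge0$ for all $q\in c$. Its elements preserve the least $q$-weight of a Laurent polynomial, for every $q\in c$. Write $T_{\fu'\fu}$ for the identification from a chamber $\fu$ of $\sigma$ to another one $\fu'$.

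\begin{prop}\label{prop:factor}
For all $k$ and all chambers $\fu\subset\sigma$ of $\Sigma_k$, there are elements $g_\fu\in G_\fu$ modulo $s^k$, compatible as $k$ varies, such that $g_{\fu'}T_{\fu'\fu}=g_\fu$.
\end{prop}

\begin{proof}
Suppose the elements are given modulo $s^k$. For each chamber $\fu$ of $\Sigma_{k+1}$, lift the element of the chamber of $\Sigma_k$ containing it to $\tilde g_\fu\in G_\fu$. The elements $\tilde g_{\fu'}T_{\fu'\fu}\tilde g_\fu^{-1}$ are central modulo $s^{k+1}$ and satisfy the cocycle condition. So they have the form $\exp(h_{\fu'}-h_\fu)$, with each $h_\fu$ a finite combination of the $s^kz^m$ with $\phi(m)=-k$.

If $\fu$ and $\fu'$ share a facet $c$, this element lies in $G_c$, by Proposition \ref{prop:ham} and \eqref{eq:cross}. Hence $z^m$ has the same coefficient in $h_\fu$ and $h_{\fu'}$ whenever $\pair{\,\cdot}{m}$ is negative somewhere on $c$. The set $\{q\in\sigma:\pair qm<0\}$ is convex, so this coefficient is the same for all chambers that meet it. Subtract that multiple of $s^kz^m$ from every $h_\fu$. After doing so for all $m$, we have $\exp(h_\fu)\in G_\fu$. Put $g_\fu=\exp(-h_\fu)\tilde g_\fu$.
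\end{proof}

In the limit we get elements $g_x\in G$ for generic $x\in\sigma$, and an injective Poisson homomorphism
\[
\psi_\sigma=g_x\circ\varepsilon_x:A\longrightarrow L_\sigma
\]
that does not depend on $x$. Let $\sigma^\vee=\{m\in\Lambda_\sigma:\pair qm\ge0\text{ for all }q\in\sigma\}$. Since the residue form is nondegenerate, this monoid spans a strictly convex cone of dimension $n$.

\begin{prop}\label{prop:val}
The image of $\psi_\sigma$ lies in $\C[[\sigma^\vee]][\Lambda_\sigma]$. For $q\in\sigma$ and $0\ne f\in A$, let $v_q(f)$ be the least $q$-weight in $\psi_\sigma(f)$. Then:
\begin{enumerate}
\item $v_q$ is a valuation, and $v_q(f)$ is concave and rational piecewise linear in $q\in\sigma$;
\item if $F=s^df\in\cA$, then $v_q(f)=\min\{a:F_a\ne0\}$ in \eqref{eq:comp};
\item $v_q$ is independent of $\sigma\ni q$, and is given by \eqref{eq:formula} for generic $q$;
\item $v_q$ has a pole if $q\ne0$.
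\end{enumerate}
\end{prop}

\begin{proof}
Choose nested chambers $\fu_k\in\Sigma_k$ in $\sigma$ containing $q$. Modulo $s^k$, the element $\psi_\sigma(F)$ is obtained from the expansion of $F$ in $\fu_k$ by an element of $G_{\fu_k}$. So the two have the same least $q$-weight, which is bounded uniformly in $k$. Taking for $q$ the generators of $\sigma$, we see that the support of $\psi_\sigma(f)$ lies in a translate of $\sigma^\vee$. Products and brackets of such series are computed by the same finite sums in $L_\sigma$ and in $\C[[\sigma^\vee]][\Lambda_\sigma]$. Thus $v_q$ is the pullback of a monomial valuation. By Dickson's lemma, $v_q(f)$ is the minimum of finitely many of the linear functions $\pair{q}{m}$. This proves (1).

Letting $k\to\infty$ gives (2) in $\hA_\sigma$. It then holds in the subring $\hA_\tau$, where $\tau$ is the smallest cone containing $q$, and (3) follows. Finally, $z^{e_j}$ occurs in $\psi_\sigma(\theta_{e_j})$ for $e_j\in\sigma$. So $v_q(\theta_{e_j})\le\pair q{e_j}$, and (4) follows from Lemma \ref{lem:sign}.
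\end{proof}

We have constructed a continuous map $\nu:B\to\Val$.

\begin{prop}\label{prop:cover}
The map $\nu$ is a piecewise linear surjection onto $S$. On each maximal cone of a suitable rational subdivision of $\Sigma$, it is given in oriented coordinates on a cone of $S$ by
\begin{equation}\label{eq:local}
q\longmapsto(\pair q{m_1},\dots,\pair q{m_n}),
\end{equation}
where $m_1,\dots,m_n$ is an oriented basis of $\Lambda_\sigma$.
\end{prop}

\begin{proof}
For generic $q$, apply Lemma \ref{lem:jac} to $\psi_\sigma$ with $\lambda=\pair q{\cdot\,}$. By Corollary \ref{cor:res}, $v_q$ lies in $S$ and has the form \eqref{eq:local}. As $S$ is closed, $\nu(B)\subset S$. Write a component of $E'$ as a difference of very ample divisors. This expresses its value under a valuation as a difference of two minima of values of finitely many rational functions. By Proposition \ref{prop:val}(1), $\nu=\operatorname{ret}\circ\nu$ is rational piecewise linear, and each linear piece is determined by its value at a generic point.

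The map \eqref{eq:local} has determinant $N^2>0$. So $\nu:B\setminus\{0\}\to S\setminus\{0\}$ is a proper map of connected oriented pseudomanifolds that preserves the orientation on every maximal cone. Its degree is the number of preimages of any general point, and it is positive. Hence $\nu$ is surjective.
\end{proof}

We will use the extension theorem \cite[Theorem 1.5]{GKKP} twice. It says that on a log canonical pair with reduced boundary, a logarithmic form on the snc locus extends to any log resolution, with at most logarithmic poles along the divisors over the non-klt locus.

\begin{proof}[Proof of Theorem \ref{thm:sympl}]
By Propositions \ref{prop:cover} and \ref{prop:val}(4), every nonzero point of $S$ has a pole. So no log canonical center of $(\bar X,\partial)$ meets $X$. As $K_X\sim0$, the singularities of $X$ are canonical, and $S=X^\trop(\R)$.

If $f\Omega^{\otimes k}$ is a logarithmic pluricanonical form, then $f$ has no pole on $X$ or along $\partial$, so it is constant. Thus $X$ is log Calabi--Yau, and its boundary is maximal by Corollary \ref{cor:res}. The form $\omega_X$ extends as required by Proposition \ref{prop:lc}(3) and the extension theorem.
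\end{proof}

\subsection{Concavity}
\begin{prop}\label{prop:concave}
For $0\ne f\in A$, the function $q\mapsto v_q(f)$ is concave across every codimension one cone $\rho\in\Sigma$.
\end{prop}

\begin{proof}
The orthogonal of $\Lambda_\rho$ for the residue form is generated by a vector $u\in\Lambda_\rho$. Choose its sign so that $\phi(u)\le0$. Label the adjacent maximal cones $\sigma_\pm$ so that $\pm\pair{\,\cdot}{u}\ge0$ on $\sigma_\pm$, and identify their lattices by parallel transport. It suffices to work near a point $q\in\rho$ whose coordinates are linearly independent over $\Q$. Then the monomials of $q$-weight zero are the powers of $z^u$, and $q$ is interior to a slab for every $k$.

Consider the component of $f$ of least $q$-weight. Its expansion in the chambers on the side $\sigma_-$ is $z^mP(z^u)$, for a Laurent series $P$. By \eqref{eq:slab}, its expansion on the side $\sigma_+$ is this series times a unit of $\C[[z^u]]$.

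The elements of Proposition \ref{prop:factor} act on these lowest components through Hamiltonians $z^{ju}$ with $j>0$. On the side $\sigma_-$ no such Hamiltonian is allowed. On the side $\sigma_+$ they multiply by another unit of $\C[[z^u]]$. So $z^mP(z^u)$ is the lowest component of $\psi_{\sigma_-}(f)$. Its support lies in a translate of $\sigma_-^\vee$, which forces $P$ to be a Laurent polynomial. For $q'$ near $q$, the value $v_{q'}(f)$ is computed by the highest term of $P$ on $\sigma_-$, and by the lowest term on $\sigma_+$. In both cases
\[
v_{q'}(f)=\min\{\pair{q'}{m+ju}:\ z^{ju}\text{ occurs in }P\},
\]
which is concave.
\end{proof}

\section{The Degree of the Duality Map}\label{sec:degree}

It remains to show that $\nu$ is injective. We deform each point of $S$ to a valuation $v_q$, using the gradings of Lemma \ref{lem:grading}. The construction is in the spirit of Berkovich's retractions by torus actions \cite{Ber}.

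Every nonzero $\xi\in S$ has a pole, so it has a unique positive multiple in the compact polyhedron
\[
S_1=\{\xi\in S:\ \min_{e_i\in B}\xi(\theta_{e_i})/a_i=-1\}.
\]
For $\xi\in S_1$, let $\tilde\xi$ be the Gauss extension with $\tilde\xi(s)=1$. It is nonnegative on $\cA$, and it is a log canonical place of $(\cX,\V)$. The $e_i$ with $\tilde\xi(\vartheta_{e_i})=0$ span a nonzero cone $\tau(\xi)\in\Sigma$, because otherwise the product of these $\vartheta_{e_i}$ would be divisible by $s$. For $\tau\subset\tau(\xi)$, the valuation $\tilde\xi$ extends continuously to $\hA_\tau$.

\begin{lem}\label{lem:inv}
Let $q\in\tau\subset\tau(\xi)$ and $0\ne F\in\hA_\tau$. Then $\tilde\xi(F)<\infty$, and $\tilde\xi(F)=\min_a\tilde\xi(F_a)$ for the decomposition by $q$-weight.
\end{lem}

\begin{proof}
The monomial valuation $\tilde\xi$ is bounded above by a divisorial one with the same center $\mathfrak p$. By Izumi's theorem \cite{Ree}, it is therefore bounded by a multiple of the $\mathfrak p$-adic order on the normal local ring $\cA_{\mathfrak p}$, and hence on its completion. The domain $\hA_\tau$ embeds in this completion, which proves the first claim.

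Let $\delta$ be a $\C[s]$-derivation of $\cA_\tau$. Its contraction with $\Omega\wedge d\log s$ is a logarithmic form on the snc locus, so it is logarithmic on a log resolution by the extension theorem. On the resolution, $\tilde\xi$ is monomial, and $\Omega\wedge d\log s$ generates the log canonical bundle at its center. So $\delta$ is a logarithmic vector field there, and $\tilde\xi(\delta F)\ge\tilde\xi(F)$.

Continuous $\C[s]$-derivations of $\hA_\tau$ are $\hA_\tau$-linear combinations of such $\delta$, so they satisfy the same inequality. Apply this to the derivation that multiplies the component of weight $a$ by $a$. Modulo any $s^k$, the component $F_a$ is a polynomial in this derivation applied to $F$. Hence $\tilde\xi(F_a)\ge\tilde\xi(F)$ for all $a$, and the second claim follows.
\end{proof}

\begin{cons}
Let $B_1=\{q\in B:\phi(q)=1\}$, and consider the compact polyhedron
\[
\Gamma=\{(q,\xi)\in B_1\times S_1:\ q\in\tau(\xi)\}.
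\]
For $(q,\xi)\in\Gamma$, $0\le r<1$ and $0\ne F\in\cA$, decompose $F$ by $q$-weight and put
\[
w(F)=\min_a\bigl(r\,a+(1-r)\,\tilde\xi(F_a)\bigr).
\]
The weights are bounded, and $\tilde\xi(F_a)\to\infty$. So the minimum is attained, at finitely many $a$. The function $w$ is a valuation by the usual proof of Gauss's lemma: in a product, consider the sum of the smallest minimizing weights of the two factors. Let $H_r(q,\xi)$ be its restriction to $\C(X)$. Explicitly, its value on $f\in A$ is $w(s^df)-(1-r)d$ for $d\gg0$. Finally, put $H_1(q,\xi)=v_q$.
\end{cons}

\begin{prop}\label{prop:homotopy}
The map $H:[0,1]\times\Gamma\to\Val$ is continuous, $H_0(q,\xi)=\xi$, and every $H_r(q,\xi)$ has a pole.
\end{prop}

\begin{proof}
The formula for $H_0$ is Lemma \ref{lem:inv}. For $e_i\in\tau(\xi)$, the function $\vartheta_{e_i}$ is homogeneous of weight $\pair q{e_i}$ modulo $s$. So for $r<1$,
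\[
H_r(q,\xi)(\theta_{e_i})\le r\pair q{e_i}-(1-r)a_i .
\]
Multiply by $q_i$ and sum. The right side becomes $-(1-r)<0$, so there is a pole. For $r=1$ use Proposition \ref{prop:val}(4).

To prove continuity, fix $F=s^df\in\cA$. For each $k$, the space $\Gamma$ is covered by the finitely many closed sets
\[
\Gamma_c=\{(q,\xi):q\in c\subset\tau(\xi)\},\qquad c\in\Sigma_k .
\]
Let $\tau$ be the smallest cone containing $c$, and write $F=\sum_bF^{(b)}$ in $\cA_\tau/s^k$ according to the grading of Lemma \ref{lem:grading}. The truncation $\xi_k=\min(\tilde\xi,k)$ is well defined on this ring, and its value on each element is continuous in $\xi$. Lemma \ref{lem:inv}, applied to a general point of $c$, shows that $\xi_k$ of any partial sum of the $F^{(b)}$ is the minimum over its terms. Hence on $\Gamma_c$,
\begin{equation}\label{eq:trunc}
\min(\tilde\xi(F_a),k)=\min_{b(q)=a}\xi_k(F^{(b)}),
\end{equation}
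where an empty minimum is read as $k$.

Fix $r_0<1$. Both the weights of $F$ and the values $\tilde\xi(F)$ are bounded uniformly on $\Gamma$. So for large $k$ and $r\le r_0$, the terms with $\tilde\xi(F_a)\ge k$ do not affect $w(F)$, even when $\tilde\xi(F_a)$ is replaced by $k$. By \eqref{eq:trunc},
\[
w(F)=\min_{F^{(b)}\ne0}\bigl(r\,b(q)+(1-r)\,\xi_k(F^{(b)})\bigr)
\]
on $[0,r_0]\times\Gamma_c$. This is continuous.

Now consider a point $(1,q_0,\xi_0)$. Proposition \ref{prop:val}(2) gives $w(F)\ge r\,v_q(f)$, which proves lower semicontinuity there. Let $a=v_{q_0}(f)$. The component $F_a$ of $q_0$-weight $a$ is nonzero, so by Lemma \ref{lem:inv} we can choose $k>\tilde\xi_0(F_a)$. It suffices to consider the sets $\Gamma_c$ containing $(q_0,\xi_0)$. For each of these, \eqref{eq:trunc} gives a $b$ with $b(q_0)=a$ such that $\xi_k(F^{(b)})<k$ at $\xi=\xi_0$, and hence for all nearby $\xi$. Applying \eqref{eq:trunc} again gives
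\[
w(F)\le r\,b(q)+(1-r)k
\]
near $(1,q_0,\xi_0)$. The right side tends to $a$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pi_1,\pi_2$ be the projections of $\Gamma$ to $B_1$ and $S_1$. The fibers of $\pi_2$ are nonempty simplices. By the Vietoris--Begle theorem there is a class $\eta\in H_{n-1}(\Gamma,\Z)$ with $\pi_{2*}\eta=[S_1]$. Write $\pi_{1*}\eta=l\,[B_1]$ with $l\in\Z$.

By Proposition \ref{prop:homotopy}, $\operatorname{ret}\circ H$ is a homotopy from $\pi_2$ to $\nu\circ\pi_1$ inside $S'\setminus\{0\}$. Therefore
\[
[S_1]=l\deg(\nu)\,[S_1]\quad\text{in }H_{n-1}(S'\setminus\{0\},\Z).
\]
The link of $S'$ has dimension $n-1$, so the nonzero cycle $[S_1]$ has infinite order in its homology. Thus $l\deg(\nu)=1$, and $\deg(\nu)=1$.

Subdivide $B$ and $S$ so that $\nu$ maps each cone isomorphically onto a cone. By Proposition \ref{prop:cover}, it is bijective on maximal cones. Let $\sigma$ be a maximal cone of $B$ and $\rho$ a facet of it. The neighbor of $\sigma$ across $\rho$ must then map to the neighbor of $\nu(\sigma)$ across $\nu(\rho)$. The maximal cones containing a given cone of $S$ are connected through facets containing it, so that cone has only one preimage. Hence $\nu$ is a piecewise linear homeomorphism onto $S=X^\trop(\R)$. Formula \eqref{eq:formula} is Proposition \ref{prop:val}(3).

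(1) The statement about integer points follows from \eqref{eq:local}, since the $m_j$ form a basis. At the corresponding $0$-stratum, $\{y_i,y_j\}/y_iy_j$ takes the value $\pair{m_i}{m_j}$. So the linear map \eqref{eq:local} sends $m_i$ to the value there of the Hamiltonian vector field of $\log y_i$. The residue form of $\omega_X$ on these vectors is again $\pair{m_i}{m_j}$.

(2) This follows from Propositions \ref{prop:val}(1) and \ref{prop:concave}.

(3) For $q\in B(\Z)^\vee$ the $q$-weights are integers, so \eqref{eq:comp} is a finite sum for $F\in\cA$. Let $K$ be the fraction field of $\hA_\tau$, where $q\in\tau$. Then $F\mapsto\sum_aF_ay^a$ is an injective homomorphism $\cA\to K[y^{\pm1}]$ that sends $s$ to a constant. It induces an injection $A\to K[y^{\pm1}]$. By Proposition \ref{prop:val}(2), the order at $y=0$ is $v_q$. Replacing $\omega$ by $-\omega$ changes the sign of every weight, so the order at $y=\infty$ is $v_q^-$.
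\end{proof}

Corollary \ref{cor:basis} follows from part (1), since $B(\Z)^\vee=B(\Z)$ when $\omega$ is principal.

\end{document}
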